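\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=red,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathbb{U}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
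\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Localization on graphs with arbitrary disorder]{Anderson localization for Jacobi operators on graphs with arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Anderson localization at the bottom of the spectrum for random Jacobi operators on every graph of polynomial volume growth, with no regularity assumption on the disorder. The randomness may sit on the sites or on the bonds, and it may be Bernoulli. Examples include all periodic graphs, aperiodic tiling graphs, Sierpinski carpet graphs and band matrices. On such graphs unique continuation, on which earlier proofs for Bernoulli potentials in dimension two or more rely, can fail, and so can the Wegner estimate. We also show that strong disorder localizes the whole spectrum, for every bounded single-site law without large atoms. Both results follow from a finite-volume criterion: the initial estimate of the multiscale analysis implies localization by itself.
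\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An electron in a disordered solid is commonly described by a tight-binding Hamiltonian on the graph formed by the atoms and their bonds. States near the bottom of the spectrum are rare, and they are expected to be localized whatever the graph and whatever the law of the disorder. Shou, Wang and Zhang \cite{SWZ24} used the localization landscape of \cite{FM} to count these states for Jacobi operators on a class of Ahlfors regular graphs, allowing arbitrary site and bond disorder. In \cite{SWZ26} they derived localization from a Lifshitz tail estimate on Ahlfors regular graphs, when the bonds are not random and the potential has a bounded density. They point out there that their method excludes Bernoulli potentials.

The purpose of this paper is to prove localization for all bounded non-deterministic disorder, on all graphs of polynomial growth. The classical methods \cite{FS,vDK,AM} need a regular single-site law, and singular laws have been hard to treat even on $\Z^d$. The case $d=1$ is due to Carmona, Klein and Martinelli \cite{CKM}. After the work of Bourgain and Kenig \cite{BK} on $\R^d$ (see also \cite{GK}), localization near the edge for Bernoulli potentials was proved by Ding and Smart \cite{DS} on $\Z^2$, by Li and Zhang \cite{LZ} on $\Z^3$, and recently by Li, Liu and Zhang \cite{LLZ} on every $\Z^d$. Imbrie \cite{Im} treated potentials with many values at strong disorder. Each of these multidimensional proofs rests on a unique continuation principle, that is, a lower bound on solutions of the eigenvalue equation. A general graph has no such principle, since solutions can have finite support. Our proof uses no lower bound on solutions.

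Let $\Gamma=(\V,\mathcal E)$ be a graph with shortest-path metric $d$. We write $x\sim y$ for adjacent vertices, $B(A,r)=\{y:d(y,A)\le r\}$, and $\partial A=B(A,1)\setminus A$.

\begin{assumption}\label{ass:growth}
The graph $\Gamma$ is infinite and connected, and there is an integer $\alpha\ge5$ such that
\[
|B(x,r)|\le r^\alpha\qquad\text{for all }x\in\V,\ r\ge2.
\]
In particular, all degrees are less than $M_\Gamma:=2^\alpha$.
\end{assumption}

Any uniform polynomial bound on the volume takes this form after the exponent is increased. We assume no lower volume bound, Poincar\'e inequality or heat kernel estimate. As in \cite{SWZ24}, the Jacobi operator on $\ell^2(\V)$ is
\begin{equation}\label{eqn:H}
Hf(x)=\sum_{y:y\sim x}\big(f(x)-\mu_{xy}f(y)\big)+V_xf(x),\qquad \mu_{xy}=\mu_{yx}\in[0,1].
\end{equation}
For finite $A\subset\V$, let $H^A$ be the restriction of the matrix $H$ to $A$, and let $G^A(z)=(H^A-z)^{-1}$. The eigenfunction correlator in an interval $I$ is
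\[
Q_I(x,y)=\sup\big\{|\langle\delta_x,F(H)\delta_y\rangle|:\ F\text{ Borel},\ |F|\le\one_I\big\}.
\]

\begin{definition}
A random operator $H$ is \emph{localized in $I$} if there are $m,\zeta,C>0$ such that
\begin{equation}\label{eqn:loc}
\P\big(Q_I(x,y)>e^{-m\,d(x,y)}\big)\le Ce^{-d(x,y)^\zeta}\qquad\text{for all }x,y\in\V.
\end{equation}
\end{definition}

This property passes to finite unions of intervals, and it contains both spectral and dynamical localization. By the Borel--Cantelli lemma, almost surely $Q_I(x,y)\le C_{\omega,x}e^{-m\,d(x,y)}$ for all $x,y$. The spectrum in $I$ is then pure point by the RAGE theorem (see \cite{AW}). Each eigenspace is spanned by the exponentially decaying vectors $\one_{\{E\}}(H)\delta_x$, so it has an orthonormal basis of exponentially decaying eigenfunctions. Since $Q_I\le1$, we also get, for every $q>0$,
\[
\sup_x\ \E\sup_{t\in\R}\sum_y d(x,y)^q\,\big|\langle\delta_y,e^{-itH}\one_I(H)\delta_x\rangle\big|^2<\infty .
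\]

\subsection{Main results}

\begin{theorem}[Localization at the bottom of the spectrum]\label{thm:bottom}
Let $\Gamma$ satisfy Assumption~\ref{ass:growth}. Let $\{V_x\}$ and $\{\mu_{xy}\}$ be independent families of bounded i.i.d.\ random variables, not both constant, such that $V_x$ and $1-\mu_{xy}$ have essential infimum $0$. Then there is $E_0>0$ such that $H$ is localized in $[0,E_0]$. Almost surely $\inf\sigma(H)=0$, and $[0,E_0]$ contains infinitely many distinct eigenvalues.
\end{theorem}

Apart from the boundedness of $V_x$, the hypotheses on the disorder are those used for Lifshitz tails in \cite{SWZ24}.

\begin{theorem}[Localization at strong disorder]\label{thm:strong}
Let $\Gamma$ satisfy Assumption~\ref{ass:growth}. There is $\eps_0=\eps_0(\alpha)>0$ with the following property. Let all $V_x$ and $\mu_{xy}$ be independent, and let the $V_x$ have a common bounded law with no atom of mass greater than $\eps_0$. Then for all sufficiently large $\lambda$, the operator \eqref{eqn:H} with potential $\lambda V$ is localized in $\R$.
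\end{theorem}

This includes every bounded continuous law, however poor its modulus of continuity, and the discrete laws of \cite{Im}.

Both theorems come from a criterion for the more general operator
\begin{equation}\label{eqn:Hgen}
Hf(x)=h_xf(x)-\sum_{y:y\sim x}\mu_{xy}f(y),
\end{equation}
whose coefficients $h_x\in[-M,M]$ and $\mu_{xy}=\mu_{yx}\in[0,1]$ are independent, but not necessarily identically distributed. To \emph{cut} a vertex $y$ is to set $\mu_{yy'}=0$ for all $y'\sim y$.

\begin{definition}
Let $0<p\le\frac12$, $g\ge2$ and $E_*\in\R$.
\begin{enumerate}
\item A random variable is \emph{$(p,g)$-splittable} if it has the law of $\xi^\eta$, where $(\xi^0,\xi^1)$ is a random pair with $\xi^1-\xi^0\ge1/g$, and $\eta\in\{0,1\}$ is independent of this pair with $p\le\P(\eta=1)\le1-p$.
\item A ball $B=B(x,\ell)$ is \emph{good} for $H$ if $E_*\notin\sigma(H^B)$ and
\[
\|G^B(E_*)\|\le g^\ell,\qquad \sum_{y:\,d(x,y)=\ell}|G^B(x,y;E_*)|\le\frac1{g\ell}.
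\]
\end{enumerate}
\end{definition}

Every bounded non-constant random variable is splittable for some $p$ and $g$. This is the Bernoulli decomposition of \cite{AGKW}, recalled in Section~\ref{sec:appl}.

\begin{theorem}[Finite-volume criterion]\label{thm:crit}
Let $\Gamma$ satisfy Assumption~\ref{ass:growth}. There is $\ell_*=\ell_*(\alpha,p,M)$ with the following property. Let $g\ge2$ and $E_*\in\R$, and let $H$ be as in \eqref{eqn:Hgen}, in one of two cases:
\begin{itemize}
\item Case I (site disorder): every $h_x$ is $(p,g)$-splittable.
\item Case II (bond disorder): every $\mu_{xy}$ is $(p,g)$-splittable, and $|h_x-E_*|\ge1/g$ for all $x$.
\end{itemize}
Suppose that for one integer $\ell\ge\ell_*$ and every $x$,
\begin{equation}\label{eqn:initial}
\P\big(B(x,\ell)\text{ is good for }H\big)\ge1-\ell^{-33\alpha^3}.
\end{equation}
In Case II, suppose also that \eqref{eqn:initial} holds when any one given vertex is cut. Then $H$ is localized in $I=\{E:|E-E_*|<\frac12g^{-3\ell}\}$.
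\end{theorem}

\begin{corollary}[Lifshitz tails imply localization]\label{cor:lif}
In the setting of Theorem~\ref{thm:bottom} there is $\ell_1$ such that the following holds. If $0\le E\le\frac12$, and if for one integer $\ell\ge\ell_1$ and every $x$,
\begin{equation}\label{eqn:lif}
\P\big(\inf\sigma(H^{B(x,\ell)})\ge E+\ell^{-1/2}\big)\ge1-\ell^{-33\alpha^3},
\end{equation}
then $H$ is localized in $[0,E]$.
\end{corollary}

\begin{remark}
Let $u_B=(H^B)^{-1}\one$ be the landscape function of $B$. The landscape uncertainty principle \cite[\S2.1]{SWZ24} gives $\inf\sigma(H^B)\ge\min_B1/u_B$. So \eqref{eqn:lif} can be checked on the effective potential $1/u_B$, at a single scale.
\end{remark}

\begin{remark}
The exponent $\zeta$ that we obtain is small, and we have not tried to optimize any exponent. The proof does not cover unbounded potentials or graphs of exponential growth.
\end{remark}

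\subsection{Graphs without unique continuation}
Theorems~\ref{thm:bottom} and \ref{thm:strong} apply to all periodic graphs, to the Penrose tiling, to Sierpinski gasket and carpet graphs, and to Cayley graphs of nilpotent groups. They also apply to every infinite connected subgraph of these, such as a supercritical percolation cluster. Finitely supported eigenfunctions occur on the kagome lattice, on Penrose graphs \cite{DEFM} and on the gasket \cite{Te}. Imbrie \cite{Im} names the kagome lattice as an example to which his method does not extend.

Such eigenfunctions can occur at arbitrarily low energies. For each $n\ge1$, attach two paths of $n$ vertices to every vertex in a periodic subset of $\Z^d$, using disjoint subsets for different $n$. Take $\mu\equiv1$ and $V_x\in\{0,1\}$. Whenever $V$ vanishes on such a pair of paths, there is an eigenfunction supported on the pair with eigenvalue $2-2\cos\frac{\pi}{2n+1}$. These deterministic energies are almost surely eigenvalues of infinite multiplicity, and they accumulate at $0$. Thus no Wegner estimate holds in any interval $[0,E_0]$, although Theorem~\ref{thm:bottom} applies.

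\subsection{Bond percolation and random band models}
For $V\equiv0$ and $\mu_{xy}\in\{0,1\}$, the operator \eqref{eqn:H} is the pseudo-Dirichlet Laplacian of bond percolation on $\Gamma$. Its Lifshitz tails on $\Z^d$ are known \cite{KM,KN,SWZ24}. Theorem~\ref{thm:bottom} shows that the states in the tail are localized, on every graph of polynomial growth and for every bond probability in $(0,1)$. The same holds for the random band models of \cite{SWZ24}, with any non-constant law of the entries. In these models $H$ is not monotone in the random variables.

\subsection{Outline}
We follow the scheme of Fr\"ohlich and Spencer \cite{FS}, in which sparse clusters of defects are removed scale by scale. We do not ask that a cluster be non-resonant. We ask only that it be \emph{screened}: every solution must grow outwards across a distant layer around it. Eigenfunctions that do not reach this layer play no role.
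\begin{itemize}
\item Section~\ref{sec:pre} constructs the defects and proves a maximum principle away from them.
\item Section~\ref{sec:screen} shows that clusters are screened with high probability. The number of solutions that decay away from a cluster cannot increase from one layer to the next. A local change of the disorder makes it decrease with a probability that is not too small.
\item Section~\ref{sec:crit} passes from fixed energies to \eqref{eqn:loc} and proves Theorem~\ref{thm:crit}.
\item Section~\ref{sec:appl} deduces Corollary~\ref{cor:lif} and Theorems~\ref{thm:bottom} and \ref{thm:strong}.
\end{itemize}
The idea of removing resonances one at a time, with one influential site in each annulus, is due to Imbrie \cite{Im}. Stepwise reduction of a corank also appears for random symmetric matrices in \cite{CTV}. The new points in Section~\ref{sec:screen} are that influence is measured relative to the size of the solution on the current layer, and that the influential site need not be predictable. The two-ball estimate of Section~\ref{sec:crit} is in the tradition of \cite{vDK}, and its derivation from fixed-energy bounds is related to \cite{ETV,Ch}.

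In Sections~\ref{sec:pre}--\ref{sec:crit}, $C$ denotes constants that depend only on $\alpha,p,M$ and may vary from one occurrence to the next. The scale $\ell$ is large in terms of $\alpha,p,M$, and all estimates are uniform in $g\ge2$.

\section{Preliminaries}\label{sec:pre}

Until Section~\ref{sec:appl} we assume the hypotheses of Theorem~\ref{thm:crit}. We may assume $|E_*|\le M+M_\Gamma+1$, since otherwise $I$ misses the spectrum. Set
\[
T=g^{2\ell},\qquad \delta=g^{-3\ell},\qquad \U=\{z\in\C:|z-E_*|\le\delta\},\qquad \loc\psi_x=\max_{B(x,1)}|\psi| .
\]

\subsection{Coins and the initial scale}
We enlarge the probability space so that each $h_x$ in Case I, and each $\mu_{xy}$ in Case II, is given by a triple $(\xi^0,\xi^1,\eta)$. We call $\eta$ a \emph{coin}. The \emph{variables in $A$} are those attached to vertices of $A$ and to edges with both ends in $A$. Every event below is a countable combination of semialgebraic conditions on these variables, so it is measurable.

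In Case I, the \emph{coins of $x$} consist of the one coin at $x$, and the \emph{cell} of $x$ is $C_x=\{x\}$. In Case II, the coins of $x$ are those of the edges at $x$, and $C_x=B(x,1)$. Let $[\omega]_x$ be the set of configurations that differ from $\omega$ only in the coins of $x$. A \emph{modification at $x$} is a new choice of the coins of $x$ or, in Case II, the cutting of $x$. It changes $H$ only in the block $C_x\times C_x$.

Say that $x\notin\cD_0$ if every ball $B(x',\ell)$ with $x'\in B(x,1)$ is good for $H$, and also for every operator obtained from $H$ by a modification at one vertex.

\begin{lemma}[initial scale]\label{lem:zero}
We have $\P(x\in\cD_0)\le e^{-2}\ell^{-32\alpha^3}$. Let $x\notin\cD_0$ and $z\in\U$, and let $H'$ be obtained from $H$ by modifications at vertices that are mutually more than $4\ell$ apart. Then for every $\psi:\V\to\C$,
\[
\loc\psi_x\le\max_{y\in B(x,2\ell)}\max\big\{g^{-1}|\psi(y)|,\ T|(H'-z)\psi(y)|\big\}.
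\]
\end{lemma}

\begin{proof}
Prescribing the coins of one vertex multiplies the probability of an event by at most $p^{-M_\Gamma}$. At most $C\ell^\alpha$ modifications are relevant, so the first claim follows from \eqref{eqn:initial}.

A ball $B=B(x',\ell)$ with $x'\in B(x,1)$ is affected by at most one of the modifications, so it is good for $H'$. The Green's function of $H'$ in $B$ satisfies $\|G^B(z)\|\le2g^\ell$ and $\|G^B(z)-G^B(E_*)\|\le2g^{-\ell}$. Green's representation formula then gives
\[
|\psi(x')|\le2\ell^\alpha g^\ell\max_B|(H'-z)\psi|+\frac{2M_\Gamma}{g\ell}\max_{\partial B}|\psi| ,
\]
which implies the second claim.
\end{proof}

\subsection{Defects, layers and screening}
Let $L_0=\ell^2$ and $L_{k+1}=L_k^{16\alpha^2}$. When the level $k$ is understood, we write
\[
L=L_k,\quad \Lambda=L_{k+1},\quad w=L^4,\quad N=L^{2\alpha},\quad J=L^{13\alpha},\quad \rho=L^{14\alpha},\quad \eps=g^{-L^3}.
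\]
Then $4Jw\le\rho$ and $N\rho^\alpha\le\Lambda/L^2$. Any fixed power of $T\Lambda$ is at most $\eps^{-1/10}$.

For $z\in\U$ we define decreasing sequences of \emph{defect sets} $\cD_k=\cD_k(z)$ and \emph{regular sets} $R_k=R_k(z)$, starting from $\cD_0$ and $R_0=\V$. Suppose that $\cD_k$ and $R_k$ are given. For a set $K$ with $1\le|K|\le N$ and for $0\le j\le J$, define
\begin{gather*}
S_j=\{x\in R_k:|d(x,K)-jw|\le L\},\qquad a_j(\psi)=\|\psi\|_{\ell^2(S_j)},\\
\cL_j=\{\psi:B(K,\rho)\to\C:\ (H-z)\psi=0\text{ on }B(K,jw)\}.
\end{gather*}
We call $S_j$ the $j$th \emph{layer} of $K$. Note that $|S_j|\le|B(K,\rho)|\le\Lambda$. For $j\ge1$, consider the Hermitian form
\[
\Phi_j(\psi)=\Lambda^2a_{j-1}(\psi)^2-a_j(\psi)^2 ,
\]
and let $n_j$ be the largest dimension of a subspace of $\cL_j$ on which $\Phi_j$ is positive definite. We say that $K$ is \emph{screened} if $n_J=0$, that is, if $a_J\ge\Lambda a_{J-1}$ on $\cL_J$.

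A \emph{cluster} is a class of points of $\cD_k$ that can be joined within $\cD_k$ by jumps of length at most $2\rho+1$. The $\rho$-neighborhoods of the clusters are connected and pairwise disjoint. A cluster $K$ is \emph{removed} if
\begin{equation}\label{eqn:removed}
|\cD_k\cap B(K,\Lambda/4)|\le N\quad\text{and}\quad K\text{ is screened}.
\end{equation}
Finally, set
\[
\cD_{k+1}=\cD_k\setminus\bigcup_{K\text{ removed}}K,\qquad R_{k+1}=R_k\setminus\bigcup_{K\text{ removed}}B(K,\rho).
\]
A cluster with at most $N$ points has diameter at most $N(2\rho+1)\le\Lambda/8$. By induction on $k$ we obtain the following locality property:
\begin{equation}\label{eqn:local}
\text{the events }\{x\in\cD_k\}\text{ and }\{x\in R_k\}\text{ depend only on the variables in }B(x,L_k).
\end{equation}

A \emph{chain} is a finite sequence of vertices with consecutive distances at most $2\ell$. For $A,R\subset\V$, let $\cN_R(A)$ be the set of endpoints of chains that start in $A$ and have no interior vertex in $R$. Write $\cN_k=\cN_{R_k}$. The \emph{$R$-hull} of $A$ is $\widehat A=A\cup(\cN_R(A)\setminus R)$. Concatenating chains shows that
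\begin{equation}\label{eqn:hull}
\cN_R(\widehat A)=\cN_R(A),\qquad \partial\widehat A\subset\cN_R(\widehat A)\setminus\widehat A\subset R.
\end{equation}

\begin{lemma}[regular vertices are dense]\label{lem:dense}
A self-avoiding chain with $n\ge L_k/(4\ell)$ vertices has at most $n/10$ vertices outside $R_k(z)$. Consequently, if $R\supset R_k(z)\cap R_k(z')$ for some $z,z'\in\U$, then $\cN_R(A)\subset B(A,L_k/2)$.
\end{lemma}

\begin{proof}
Let $i<k$, and use the parameters of level $i$. Suppose that a set of diameter at most $\Lambda/8$ meets $B(K,\rho)$ for a removed cluster $K$. By \eqref{eqn:removed}, at most $N$ defects lie within $\rho$ of this set. So any such set contains at most $N\rho^\alpha\le\Lambda/L_i^2$ points of $R_i\setminus R_{i+1}$.

The chain splits into at most $1+16\ell n/\Lambda\le20\ell n/\Lambda$ sets of diameter at most $\Lambda/8$. It therefore has at most $20\ell n/L_i^2$ points in $R_i\setminus R_{i+1}$. Summing over $i$ gives the first claim. If a chain joins points more than $L_k/2$ apart, then its loop erasure has $n>L_k/(4\ell)\ge\ell/4$ vertices. At least $4n/5>2$ of them are in $R$, which gives the second claim.
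\end{proof}

\subsection{A maximum principle on the regular set}
An operator $H'$ is \emph{admissible at level $k$} if it is obtained from $H$ by modifications at vertices of $R_k$ that are mutually more than $4\ell$ apart. This includes $H'=H$. The defects, regular sets and layers below are always those of $H$. Put
\[
\theta_k(t)=g^{-(t-L_k)_+/(3\ell)},\qquad\text{so that}\qquad \theta_k(t)\le\eps^3\ \text{ for }t\ge w/2 .
\]

\begin{proposition}[maximum principle]\label{prop:max}
Let $H'$ be admissible at level $k$, let $\psi:\V\to\C$, and put $f=(H'-z)\psi$. Let $\Omega$ be finite with $d(\Omega,\cD_k)>L_k$, and suppose that $f=0$ on $B(\Omega,L_k)\setminus B(R_k,1)$. Then for each $x\in\Omega\cap R_k$ there is $y\in\cN_k(\Omega)$ such that
\[
\loc\psi_x\le\theta_k\big(d(x,y)\big)\max\big\{T|f(y)|,\ \one_{R_k\setminus\Omega}(y)|\psi(y)|\big\}.
\]
\end{proposition}

\begin{proof}
We may assume $\loc\psi_x>0$. We first prove the following statement by induction on $k$.

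\smallskip
\noindent\textbf{One step.} \emph{Let $H'$ be admissible at level $k$, let $x\in R_k$ with $d(x,\cD_k)>L_k$, and let $f=0$ on $B(x,L_k)\setminus B(R_k,1)$. Then there is $y\in\cN_k(x)$ such that either $T|f(y)|\ge\loc\psi_x$, or else $y\in R_k$ and $|\psi(y)|\ge g\loc\psi_x$.}
\smallskip

For $k=0$ this is Lemma~\ref{lem:zero}. Assume it at level $k$, and let the hypotheses hold at level $k+1$. We construct points $x_0=x,x_1,\dots$ in $R_k\cap\cN_{k+1}(x)$, each at distance at least $(J-1)w-L$ from every removed cluster of level $k$. We stop as soon as $x_i\in R_{k+1}$ with $i\ge1$. Since $\cN_{k+1}(x)\subset B(x,\Lambda/2)$, all these points are more than $\Lambda/2$ away from $\cD_{k+1}$. Hence $d(x_i,\cD_k)>L$.

Suppose that $x_i$ lies in the layer $S_{J-1}$ of a removed cluster $K$. The set $B(K,\rho)$ is connected and disjoint from $R_{k+1}$, so $i\ge1$ and $B(K,\rho)\subset\cN_{k+1}(x)$. The set $B(K,Jw)$ is far from $R_{k+1}$, so $(H-z)\psi=f=0$ on it. Since $K$ is screened, there is $x_{i+1}\in S_J$ with $|\psi(x_{i+1})|\ge\Lambda^{1/2}|\psi(x_i)|$. This point is more than $\rho$ away from all other clusters.

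Otherwise $x_i$ is more than $(J-1)w+L$ away from every removed cluster. We apply the level $k$ statement at $x_i$, and obtain $y\in\cN_k(x_i)\subset\cN_{k+1}(x)$ with $d(x_i,y)\le L/2$. If the first alternative holds, we are done. If not, we put $x_{i+1}=y$.

We have $|\psi(x_1)|\ge g\loc\psi_x$, and each later move at least doubles $|\psi|$. Since $\cN_{k+1}(x)$ is finite, the construction stops. This proves the statement at level $k+1$.

Now repeat the step from $x$ until the first alternative occurs or we leave $\Omega$. This happens after finitely many steps, say $s$, at a point $y\in\cN_k(\Omega)$. We obtain the asserted inequality with the factor $g^{-(s-1)}$ in place of $\theta_k$. The steps concatenate to a chain from $x$ to $y$ with at most $s+1$ vertices in $R_k$. If $d(x,y)\ge L_k$, then Lemma~\ref{lem:dense}, applied to the loop erasure, gives $s+1\ge\frac9{10}\,d(x,y)/(2\ell)$. Hence $s-1\ge d(x,y)/(3\ell)$.
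\end{proof}

We will mostly use Proposition~\ref{prop:max} in the annuli
\[
\Omega(i,i')=\{x:\ iw+L<d(x,K)<i'w-L\}.
\]
Call $(i,i')$ \emph{clean} if no $x\in\cD_k$ has $iw<d(x,K)<i'w$. In that case $\Omega(i,i')$ is more than $L$ away from $\cD_k$. The points $y\in R_k\setminus\Omega(i,i')$ that can occur in the proposition lie in $S_i\cup S_{i'}$.

\begin{lemma}[monotonicity]\label{lem:mono}
Let $1\le i<J$, and let $(i-1,i+1)$ be clean. If $\psi\in\cL_{i+1}$ and $\Phi_{i+1}(\psi)>0$, then
\[
0<a_i(\psi)\le\eps^2a_{i-1}(\psi),
\]
and in particular $\Phi_i(\psi)>0$. Hence $n_{i+1}\le n_i$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:max} in $\Omega(i-1,i+1)$ gives $a_i\le\Lambda^{1/2}\eps^3\max\{a_{i-1},a_{i+1}\}$. Since $a_{i+1}<\Lambda a_i$, we have $a_i>0$, and the maximum must be $a_{i-1}$.
\end{proof}

\section{Proof of the screening estimate}\label{sec:screen}

In this section $z\in\U$ is fixed. We prove that defects are rare, even when the variables in one ball are prescribed.

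\begin{proposition}[defects are rare]\label{prop:rare}
For all $k\ge0$ and $x,x_0\in\V$, and for all values of the variables in $B(x_0,2L_k)$, the conditional probability that $x\in\cD_{k+1}(z)$ is at most $e^{-L_k}$.
\end{proposition}

The key input concerns three consecutive layers. Fix $k$ and a deterministic set $K$ with $1\le|K|\le N$. For $3\le j\le J-3$, let
\[
\cA_j=\{(j-1,j+3)\text{ is clean and }n_{j+3}=n_j\ge1\},\qquad O_j=\{x:|d(x,K)-(j+1)w|\le L\}.
\]

\begin{lemma}[one round]\label{lem:round}
Given all variables except the coins of the vertices in $O_j$, the conditional probability of $\cA_j$ is at most $1-L^{-5\alpha}$.
\end{lemma}

The proof of the lemma occupies Sections~\ref{subsec:compare}--\ref{subsec:count}.

\begin{proof}[Proof of Proposition~\ref{prop:rare}]
Let $p_k=\sup_x\P(x\in\cD_k)$. We assume inductively that $p_k\le e^{-2}L_{k+1}^{-\alpha}$. This holds for $k=0$ by Lemma~\ref{lem:zero}, and the conclusion at level $k$ implies it at level $k+1$. All probabilities in the rest of the proof are conditional on the variables in $B(x_0,2L)$. If $x\in\cD_{k+1}$, then one of two things happens.

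The first possibility is that $B(x,\Lambda/2)$ contains more than $N$ points of $\cD_k$. Among them we can then find $L$ points outside $B(x_0,3L)$ that are mutually more than $2L$ apart. By \eqref{eqn:local} and independence, this has probability at most $(\Lambda^\alpha p_k)^L\le e^{-2L}$.

The second possibility is that the cluster of $x$ has at most $N$ points, lies in $B(x,\Lambda/2)$, and is not screened. There are at most $(\Lambda^\alpha+1)^N\le\exp(L^{3\alpha})$ candidates $K$ for this cluster. Fix one. If $K$ is an unscreened cluster, then $(0,J)$ is clean, and Lemma~\ref{lem:mono} gives
\[
L^{3\alpha}\ge|S_0|\ge n_1\ge n_2\ge\dots\ge n_J\ge1 .
\]
So $\cA_j$ fails for at most $L^{3\alpha}$ of the multiples $j$ of $3$ in $[3,J-3]$. Choose in advance $L^{3\alpha}+2$ disjoint blocks of $L^{9\alpha}$ such indices. At most one $O_j$ has coins among the variables in $B(x_0,2L)$, and we discard the block containing that index. In one of the remaining blocks, all the events $\cA_j$ occur.

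For $j'\le j-3$, the event $\cA_{j'}$ depends only on the variables in $B(K,jw+2L)$, so it does not involve the coins of $O_j$. Successive conditioning and Lemma~\ref{lem:round} bound the probability for one block by $(1-L^{-5\alpha})^{L^{9\alpha}}\le\exp(-L^{4\alpha})$. Summing over the blocks and over $K$, the second possibility also has probability at most $e^{-2L}$.
\end{proof}

\subsection{Comparison of two configurations}\label{subsec:compare}
Fix $j$, and write $\cA=\cA_j$ and $O=O_j$. Condition on all variables except the coins of $O$, so that $\omega$ ranges over a finite probability space. By \eqref{eqn:local}, the space $\cL_j$, the form $\Phi_j$, the number $n=n_j$ and the layers $S_{j-1},S_j,S_{j+2},S_{j+3}$ do not depend on $\omega$. We may assume $n\ge1$.

Fix a subspace $\mathcal Z\subset\cL_j$ of codimension $n$ on which $\Phi_j\le0$, and fix a nonzero coset of $\mathcal Z$ in $\cL_j$. For $\omega\in\cA$, choose an $n$-dimensional subspace of $\cL_{j+3}(\omega)$ on which $\Phi_{j+3}$ is positive definite. By three applications of Lemma~\ref{lem:mono}, $\Phi_j$ is positive definite on this subspace. So the subspace is complementary to $\mathcal Z$ in $\cL_j$, and it meets our coset in exactly one point, which we call $\psi_\omega$. Put
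\[
b_\omega=a_{j+2}(\psi_\omega),\qquad s_\omega(x)=\max_{C_x}|\psi_\omega| .
\]
For $\omega,\omega'\in\cA$ we then have
\begin{equation}\label{eqn:psi}
0<b_\omega\le\eps^2a_{j+1}(\psi_\omega),\qquad a_{j+3}(\psi_\omega)\le\Lambda b_\omega,\qquad \Lambda a_{j-1}(\psi_\omega-\psi_{\omega'})\le a_j(\psi_\omega-\psi_{\omega'}).
\end{equation}

Call $x\in O$ \emph{tame} for $\omega$ if some $\omega^*\in[\omega]_x$ satisfies $x\in R_k(\omega^*)$ and $d(x,\cD_k(\omega^*))>L$. Tameness of $x$ depends only on the variables in $B(x,2L)$, and it does not depend on the coins of $x$. If $\omega\in\cA$, then every point of $S_{j+1}(\omega)$ is tame.

\begin{lemma}[comparison]\label{lem:compare}
Let $\omega\in\cA$. Let $Y$ consist of one tame vertex, or of two tame vertices more than $w$ apart. Let $\omega'\in\cA$ differ from $\omega$ only in the coins of $Y$, and put $\phi=\psi_\omega-\psi_{\omega'}$.
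\begin{enumerate}
\item Let $H'$ be obtained from $H_\omega$ by modifications at $Y$. Put $F_y=\max_{C_y}|(H'-z)\phi|$ and $F=\max_{y\in Y}F_y$. Then for $y\in Y$,
\begin{equation}\label{eqn:comp1}
a_{j+2}(\phi)\le\eps(F+b_\omega+b_{\omega'}),\qquad \loc\phi_y\le TF_y+\eps(F+b_\omega+b_{\omega'}).
\end{equation}
\item With $\bar s=\max_Ys_\omega$, we have for $y\in Y$,
\begin{equation}\label{eqn:comp2}
b_{\omega'}\le C(b_\omega+\eps\bar s),\qquad s_{\omega'}(y)\le T^2s_\omega(y)+C\eps(\bar s+b_\omega).
\end{equation}
\item We have
\begin{equation}\label{eqn:green}
\Big|\sum_{x,x'}\psi_\omega(x)\,(H_\omega-H_{\omega'})(x,x')\,\psi_{\omega'}(x')\Big|\le\Lambda^4b_\omega b_{\omega'}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
At each $y\in Y$, choose the coins that witness tameness, and call the resulting configuration $\omega^*$. By \eqref{eqn:local}, $(j-1,j+3)$ is clean for $\omega^*$, and $Y\subset R_k(\omega^*)$. Thus $H'$, $H_\omega$ and $H_{\omega'}$ are all admissible for $\omega^*$. We apply Proposition~\ref{prop:max} with the regular set of $\omega^*$.

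(1) Within $B(K,(j+3)w)$, the function $(H'-z)\phi$ is supported in the cells of $Y$. So the proposition applies to $\phi$ in $\Omega(j-1,j+3)$. Using it at the points of $S_j$, together with \eqref{eqn:psi}, we get
\[
\Lambda a_{j-1}(\phi)\le a_j(\phi)\le\Lambda^{1/2}\max\{TF,\ a_{j-1}(\phi),\ a_{j+3}(\phi)\}.
\]
It follows that $a_{j-1}(\phi)$ and $a_{j+3}(\phi)$ are both at most $TF+\Lambda(b_\omega+b_{\omega'})$.

The points of $S_{j+2}$ are at distance at least $w/2$ from $S_{j-1}$, from $S_{j+3}$ and from the cells of $Y$. The same is true of $y\in Y$, except for its own cell. Using the proposition at these points gives \eqref{eqn:comp1}.

(2) Take $H'=H_{\omega'}$. Then $(H'-z)\phi=(H_{\omega'}-H_\omega)\psi_\omega$ on the cells, so $F_y\le Cs_\omega(y)$. Now \eqref{eqn:comp2} follows from \eqref{eqn:comp1} and the triangle inequality.

(3) Let $D$ be the $R_k(\omega^*)$-hull of $B(K,(j+2)w+L)$. By \eqref{eqn:hull} and Lemma~\ref{lem:dense}, $\partial D\subset R_k(\omega^*)\cap\Omega(j+2,j+3)$. The proposition in this annulus gives $\loc{\psi_\omega}_y\le\Lambda b_\omega$ for $y\in\partial D$, and similarly for $\omega'$. Both functions solve their equations on $D$. By Green's identity, the sum in \eqref{eqn:green} equals, up to sign,
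\[
\sum_{x\in D,\ y\in\partial D,\ x\sim y}\mu_{xy}\big(\psi_\omega(x)\psi_{\omega'}(y)-\psi_{\omega'}(x)\psi_\omega(y)\big).
\]
This is at most $2M_\Gamma\Lambda^3b_\omega b_{\omega'}$ in absolute value.
\end{proof}

\subsection{Influential vertices}

\begin{lemma}\label{lem:flip}
Let $\omega\in\cA$, and let $x$ be tame with $b_\omega\le\eps s_\omega(x)$. Then some configuration in $[\omega]_x$ lies outside $\cA$.
\end{lemma}

\begin{proof}
Suppose that $[\omega]_x\subset\cA$. Multiplying all the functions $\psi_{\omega'}$ by a common constant, we may assume $s_\omega(x)=1$. By \eqref{eqn:comp2}, every $\omega'\in[\omega]_x$ satisfies $b_{\omega'}\le C\eps$ and $s_{\omega'}(x)\le2T^2$. So the left side of \eqref{eqn:green} is at most $\eps$ for any two configurations in $[\omega]_x$.

\smallskip
\noindent\textbf{Case I.} Let $\omega'$ be $\omega$ with the coin at $x$ flipped. Using \eqref{eqn:comp2} with $\omega$ and $\omega'$ exchanged, we get $|\psi_{\omega'}(x)|\ge T^{-3}$. Then \eqref{eqn:green} gives $g^{-1}T^{-3}\le\eps$, which is false.

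\smallskip
\noindent\textbf{Case II.} Here we write $X\preceq X'$ for $X\le T^CX'$. Label the configurations in $[\omega]_x$ by the vector $v=(\mu_e)_{e\ni x}$, which ranges over $\Pi=\prod_e\{\xi_e^0,\xi_e^1\}$. Let $t_v=\psi_v(x)$, and let $\varphi_v$ be the vector of values of $\psi_v$ at the neighbors of $x$. Put $h=h_x-z$, so that $1/(2g)\le|h|\le C$. The equation at $x$ and \eqref{eqn:green} become
\begin{equation}\label{eqn:star}
v\cdot\varphi_v=ht_v,\qquad |t_v\,v\cdot\varphi_u-t_u\,u\cdot\varphi_v|\le\eps\qquad(u,v\in\Pi),
\end{equation}
where the dot product is bilinear.

\emph{Step 1: some $t_u$ is small.} Suppose that $t=\min_v|t_v|$ is positive, and put $\chi_v=\varphi_v/t_v$. Then $v\cdot\chi_v=h$ and $|v\cdot\chi_u-u\cdot\chi_v|\le\eps/t^2$. Let $o=(\xi^0_e)_e$, and let $o^e$ differ from $o$ in the coordinate $e$ only. Taking $u=o^e$ and $u=o$ and subtracting, we find
\[
\Big|\chi_v(e)-\frac{v\cdot(\chi_{o^e}-\chi_o)}{\xi^1_e-\xi_e^0}\Big|\le\frac{2g\eps}{t^2}.
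\]
Multiply by $v_e$ and sum over $e$. This gives a homogeneous quadratic polynomial $P$ with $|h-P(v)|\preceq\eps/t^2$ for all $v\in\Pi$.

The multilinear monomials form a basis of the functions on $\Pi$. Define a linear functional $\beta$ on these functions by
\[
\beta(1)=1,\qquad \beta(v_e)=\frac{\xi_e^0\xi_e^1}{\xi_e^0+\xi_e^1},
\]
and $\beta=0$ on multilinear monomials of higher degree. Its norm with respect to the supremum norm is at most $Cg^{M_\Gamma}$. On $\Pi$ we have $v_e^2=(\xi_e^0+\xi_e^1)v_e-\xi_e^0\xi_e^1$, so $\beta(v_e^2)=0$, and therefore $\beta(P)=0$. Hence $|h|\preceq\eps/t^2$. In all cases there is thus $u\in\Pi$ with $|t_u|\preceq\eps^{1/2}$.

\emph{Step 2: every $t_v$ is small.} By \eqref{eqn:star}, $|t_v|\,|v\cdot\varphi_u|\preceq\eps^{1/2}$. The function $(H_v-z)(\psi_v-\psi_u)$ equals $v\cdot\varphi_u-ht_u$ at $x$, and it is at most $|t_u|$ in absolute value at the neighbors of $x$. So \eqref{eqn:comp1} gives $|t_v|\preceq|v\cdot\varphi_u|+\eps^{1/2}$. Multiplying by $|t_v|\preceq1$, we get $|t_v|\preceq\eps^{1/4}$ for all $v$.

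\emph{Step 3: every $\varphi_u$ is small.} Let $H'$ be the operator with $x$ cut. Then $|(H'-z)\psi_v|\le C|t_v|$ on $C_x$. By \eqref{eqn:comp1}, $\|\varphi_v-\varphi_u\|_\infty\preceq\eps^{1/4}$ for all $u,v\in\Pi$. Together with $v\cdot\varphi_v=ht_v$, this gives $|v\cdot\varphi_u|\preceq\eps^{1/4}$ for all $u,v$. Taking $v=o^e$ and $v=o$ and subtracting, we obtain $|\varphi_u(e)|\preceq\eps^{1/4}$.

Steps 2 and 3 give $s_\omega(x)\preceq\eps^{1/4}$, which contradicts $s_\omega(x)=1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:round}}\label{subsec:count}
We map each $\omega\in\cA$ to several configurations outside $\cA$, and bound the total weight that any one of them receives.

For $\omega\in\cA$, let $s^*_\omega$ be the maximum of $s_\omega$ over the tame vertices, and put
\[
X_\omega^i=\{x\text{ tame}:\ s_\omega(x)\ge T^{-3i}s^*_\omega\}.
\]
These sets increase with $i$, and $1\le|X_\omega^i|\le\Lambda$. So there is $0\le i\le\log_2\Lambda$ with $|X_\omega^{i+1}|\le2|X_\omega^i|$. Put $X_\omega=X_\omega^i$ for such an $i$. By \eqref{eqn:psi} we have $b_\omega\le\eps^2\Lambda^{1/2}s_\omega^*$, while $T^{3i}\le g^L$. Hence every $x\in X_\omega$ satisfies
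\begin{equation}\label{eqn:X}
b_\omega\le\eps s_\omega(x),\qquad \#\{y\text{ tame}:\ s_\omega(y)\ge T^{-3}s_\omega(x)\}\le2|X_\omega| .
\end{equation}

For $\tilde\omega\notin\cA$, let $U(\tilde\omega)$ be the set of $x\in O$ such that $x\in X_\omega$ for some $\omega\in[\tilde\omega]_x\cap\cA$. Among these $\omega$, let $\omega_x$ be one with $|X_\omega|$ smallest. By Lemma~\ref{lem:flip}, each pair $(\omega,x)$ with $\omega\in\cA$ and $x\in X_\omega$ arises in this way from some $\tilde\omega$. The class $[\tilde\omega]_x$ has at most $2^{M_\Gamma}$ elements, each of probability at most $p^{-M_\Gamma}\P(\tilde\omega)$. Therefore
\begin{equation}\label{eqn:double}
\P(\cA)=\sum_{\omega\in\cA}\sum_{x\in X_\omega}\frac{\P(\omega)}{|X_\omega|}\le\Big(\frac2p\Big)^{M_\Gamma}\sum_{\tilde\omega\notin\cA}\P(\tilde\omega)\sum_{x\in U(\tilde\omega)}\frac1{|X_{\omega_x}|}.
\end{equation}

Fix $\tilde\omega$. By greedy coloring, split $U(\tilde\omega)$ into at most $w^\alpha$ classes, each consisting of points that are mutually more than $w$ apart. Put $\tau_x=s_{\omega_x}(x)$. Let $x\ne y$ be in the same class, with $\tau_y\ge\tau_x$. The configurations $\omega_x$ and $\omega_y$ differ only in the coins of $x$ and $y$, and both vertices are tame for both configurations. By \eqref{eqn:comp2} and \eqref{eqn:X},
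\[
\tau_y\le T^2s_{\omega_x}(y)+C\eps\big(s_{\omega_x}(y)+2\tau_x\big).
\]
It follows that $s_{\omega_x}(y)\ge T^{-3}\tau_y\ge T^{-3}\tau_x$.

Now order the class by decreasing $\tau$. If $x$ is its $i$th element, then \eqref{eqn:X} gives $2|X_{\omega_x}|\ge i$. So the innermost sum in \eqref{eqn:double} is at most $2w^\alpha(1+\log\Lambda)$. Since $w^\alpha=L^{4\alpha}$, we conclude that $\P(\cA)\le(L^{5\alpha}-1)\P(\cA^c)$, which is the assertion. \qed

\section{Proof of the localization criterion, Theorem~\ref{thm:crit}}\label{sec:crit}

It is enough to prove \eqref{eqn:loc} when $d(x,y)$ is large. Put $r=\lfloor d(x,y)/12\rfloor$, and choose $k\ge1$ with $L_{k+1}\le r<L_{k+2}$. Then $L_{k-1}\ge r^{\zeta_0}$, where $\zeta_0=(16\alpha^2)^{-3}$.

We use two lemmas, which are proved at the end of the section. The first shows that the defects do not change too often with the energy. The second controls a solution inside a set, where it may be strongly resonant, by its boundary values.

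\begin{lemma}[dependence on the energy]\label{lem:energy}
For every configuration and every vertex $u$, the function $E\mapsto(\one_{\cD_k(E)}(u),\one_{R_k(E)}(u))$ has fewer than $L_k^{4\alpha}$ points of discontinuity in $I$.
\end{lemma}

For $\im z>0$, write $\nu_z(E)=\im z/|E-z|^2$.

\begin{lemma}[interior bound]\label{lem:delay}
Let $D\subset\V$ be finite. There is a list $Z_D$ of at most $|D|$ points in the open upper half-plane, depending only on the variables in $D\cup\partial D$, with the following property. If $E\in\R$, if $(H-E)\psi=0$ on $D$, and if $\psi$ is orthogonal to all eigenfunctions of $H$ supported in $D$, then
\[
\sum_{u\in D}|\psi(u)|^2\le C\sum_{z\in Z_D}\nu_z(E)\sum_{u\in\partial D}\loc\psi_u^2 .
\]
\end{lemma}

\subsection{Two distant balls}
Let $\cB_x=\{E\in I:\cD_k(E)\cap B(x,4r)\ne\varnothing\}$, and define $\cB_y$ in the same way. By \eqref{eqn:local}, these two random sets are independent. By Lemma~\ref{lem:energy}, each has at most $r^C$ connected components.

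Proposition~\ref{prop:rare} gives $\P(E\in\cB_y)\le r^Ce^{-L_{k-1}}$ for every fixed $E$. By Fatou's lemma, the same bound holds for the probability that $\cB_y$ contains an interval $(E,E+t)$ with $t>0$. If $\cB_x$ and $\cB_y$ intersect, then one of them has a component whose left endpoint $E$ is such that the other set contains either $E$ or an interval $(E,E+t)$. Conditioning on each of the two sets in turn, we obtain
\begin{equation}\label{eqn:two}
\P(\cB_x\cap\cB_y\ne\varnothing)\le r^Ce^{-L_{k-1}}.
\end{equation}

\subsection{Test energies}
For $E\in I$, let $D(E)$ be the $R_k(E)$-hull of $\{x\}$. By \eqref{eqn:hull} and Lemma~\ref{lem:dense},
\[
D(E)\subset B(x,L_k/2),\qquad \partial D(E)\subset R_k(E)\cap B(x,L_k/2).
\]
By Lemma~\ref{lem:energy}, there are at most $r^C$ distinct sets $D(E)$. Let $Z$ be the concatenation of their lists $Z_{D(E)}$. Then $|Z|\le r^C$, and $Z$ depends only on the variables in $B(x,2L_k)$.

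Let $\mathcal G_x$ be the event that
\[
\cD_i(z)\cap B(x,L_{i+2})=\varnothing\qquad\text{for all }z\in Z\cap\U\text{ and all }i\ge k+1 .
\]
Condition on the variables in $B(x,2L_k)$, which makes $Z$ deterministic. Proposition~\ref{prop:rare} then gives
\begin{equation}\label{eqn:G}
\P(\mathcal G_x^c)\le r^C\sum_{i\ge k+1}L_{i+2}^\alpha e^{-L_{i-1}}\le r^Ce^{-L_k}.
\end{equation}
Put $Y_z=R_{k+1}(z)\cap B(x,3r)$ for $z\in Z\cap\U$, and $Y_z=B(x,3r)$ for $z\in Z\setminus\U$. We claim that on $\mathcal G_x$,
\begin{equation}\label{eqn:diag}
|(H-z)^{-1}(u,u)|\le T\qquad\text{for all }z\in Z\cap\U,\ u\in Y_z .
\end{equation}
Indeed, for every $i\ge k+1$ we have $d(u,\cD_i(z))>L_{i+2}/2$, and hence $u\in R_i(z)$. Apply Proposition~\ref{prop:max} at level $i$ to the bounded function $\psi=(H-z)^{-1}\delta_u$, with $\Omega=B(u,2L_i)$. It gives $|\psi(u)|\le\max\{T,\theta_i(2L_i)\|\psi\|_\infty\}$. Letting $i\to\infty$ proves \eqref{eqn:diag}.

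We define $\mathcal G_y$ in the same way.

\subsection{The eigenfunction correlator}
Assume that $\cB_x\cap\cB_y=\varnothing$ and that $\mathcal G_x$ and $\mathcal G_y$ hold. Let $A$ be a large ball containing $B(x,5r)\cup B(y,5r)$. Let $\cK_x$ be the span of the eigenfunctions of $H$ supported in $B(x,r)$, and define $\cK_y$ likewise. These spaces are mutually orthogonal and invariant under $H^A$, and all their elements satisfy $\psi(x)\psi(y)=0$. Choose an orthonormal eigenbasis of $H^A$ in $\ell^2(A)\ominus(\cK_x\oplus\cK_y)$, and write $E_\psi$ for the eigenvalue of a basis vector $\psi$.

Let $\psi$ be a basis vector with $E=E_\psi\in I\setminus\cB_x$, and let $z\in Z$. Put $R=R_k(E)\cap R_{k+1}(z)$ if $z\in\U$, and $R=R_k(E)$ otherwise. Let $\Omega$ be the $R$-hull of $B(x,2r)$. By \eqref{eqn:hull} and Lemma~\ref{lem:dense} at level $k+1$,
\[
\Omega\subset B(x,3r),\qquad \cN_{R_k(E)}(\Omega)\setminus\Omega\subset\cN_R(\Omega)\setminus\Omega\subset Y_z\setminus B(x,2r).
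\]
Since $E\notin\cB_x$, Proposition~\ref{prop:max} applies in $\Omega$ at level $k$ and energy $E$. It gives
\[
\max_{u\in\partial D(E)}\loc\psi_u\le g^{-r/(3\ell)}\max_{Y_z}|\psi| .
\]
We insert this bound in the term $z$ of Lemma~\ref{lem:delay}, for each $z\in Z_{D(E)}$, and obtain
\begin{equation}\label{eqn:point}
|\psi(x)|^2\le r^Cg^{-2r/(3\ell)}\sum_{z\in Z}\sum_{u\in Y_z}\nu_z(E_\psi)|\psi(u)|^2 .
\end{equation}
Neither $Z$ nor $Y_z$ depends on $\psi$, so we can sum over the basis. For $z\in\U$ and $u\in Y_z$,
\[
\sum_\psi\nu_z(E_\psi)|\psi(u)|^2\le\im G^A(u,u;z)\le2T
\]
once $A$ is large, by \eqref{eqn:diag} and strong resolvent convergence. For $z\notin\U$ we have $\nu_z\le2/\delta$ on $I$. Hence
\[
\sum_{\psi:\,E_\psi\in I\setminus\cB_x}|\psi(x)|^2\le\kappa^2,\qquad\text{where }\kappa^2:=r^Cg^{3\ell}g^{-2r/(3\ell)} .
\]
The same bound holds with $y$ in place of $x$. Every $E\in I$ lies outside $\cB_x$ or outside $\cB_y$. By the Cauchy--Schwarz inequality,
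\[
\sum_{\psi:\,E_\psi\in I}|\psi(x)\psi(y)|\le2\kappa .
\]
Thus $|\langle\delta_x,F(H^A)\delta_y\rangle|\le2\kappa$ for every continuous $F$ with $|F|\le\one_I$. Letting $A\nearrow\V$ gives the same bound for $H$. Since $I$ is open, these $F$ suffice to compute $Q_I$, and so $Q_I(x,y)\le2\kappa$. Together with \eqref{eqn:two} and \eqref{eqn:G}, this proves \eqref{eqn:loc} with $m=(\log g)/(40\ell)$ and $\zeta=\zeta_0/2$. \qed

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
Let $\gamma_k$ be the largest possible number of discontinuities at level $k$, so that $\gamma_0=0$. The level $k$ discontinuities of all the vertices in $B(u,\Lambda)$ divide $I$ into at most $\Lambda^\alpha\gamma_k+1$ open intervals. On each of them, $\cD_k$ and $R_k$ are constant in $B(u,\Lambda)$. At most one cluster $K$ lies within $\rho$ of $u$. The status of $u$ at level $k+1$ can change only if $K$ satisfies the first condition in \eqref{eqn:removed}, and then only when the screening of $K$ changes.

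The space $\cL_J$ is the kernel of a real matrix of size at most $\Lambda$ whose entries are affine in $E$. Choose a minor of maximal size that is not identically zero. Away from its at most $\Lambda$ zeros, Cramer's rule gives a basis of the kernel whose entries are polynomials in $E$ of degree at most $\Lambda$. The matrix of $\Phi_J$ in this basis is negative semidefinite exactly when all coefficients of its characteristic polynomial are non-negative. These coefficients are at most $\Lambda$ polynomials in $E$, each of degree at most $2\Lambda^2$. So the screening of $K$ changes at no more than $3\Lambda^3$ points. Therefore
\[
\gamma_{k+1}+1\le(\Lambda^\alpha\gamma_k+1)(3\Lambda^3+1)\le\Lambda^{2\alpha}(\gamma_k+1),
\]
and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:delay}]
We add an absorbing boundary term, as in the usual derivation of the Breit--Wigner formula for the time delay. Let $W:\ell^2(D)\to\ell^2(\partial D)$ be the off-diagonal block of $H$. Let $\cK$ be the span of the eigenvectors of $H^D$ that are annihilated by $W$. These are the eigenfunctions of $H$ supported in $D$.

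The space $\cK^\perp\subset\ell^2(D)$ contains the range of $W^*$, and it is invariant under $H^D$. Let $\widetilde H$ be the restriction of $H^D+iW^*W$ to $\cK^\perp$, and let $Z_D$ list its eigenvalues with algebraic multiplicity. If $\widetilde H\chi=z\chi$, then $\im z\,\|\chi\|^2=\|W\chi\|^2$. If this vanished, $\chi$ would lie in $\cK$. So all points of $Z_D$ have positive imaginary part.

The equation for $\psi$ reads $(\widetilde H-E)\psi|_D=W^*\big(iW\psi|_D-\psi|_{\partial D}\big)$. The vector in parentheses is at most $C\loc\psi_u$ in absolute value at each $u\in\partial D$. Finally, the resolvent identity gives
\[
\big\|(\widetilde H-E)^{-1}W^*\big\|_{\mathrm{HS}}^2=\frac1{2i}\operatorname{tr}\big[(\widetilde H^*-E)^{-1}-(\widetilde H-E)^{-1}\big]=\sum_{z\in Z_D}\nu_z(E).\qedhere
\]
\end{proof}

\section{Applications of the criterion}\label{sec:appl}

We first recall the Bernoulli decomposition \cite{AGKW}. Let $\mathsf q$ be the quantile function of a bounded non-constant law, let $0<\vartheta<1$, and let $t$ be uniform on $(0,1)$. Put
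\begin{equation}\label{eqn:split}
\xi^0=\mathsf q(\vartheta t),\qquad \xi^1=\mathsf q\big(\vartheta+(1-\vartheta)t\big),\qquad \P(\eta=0)=\vartheta .
\end{equation}
Then $\xi^\eta$ has the given law. Considering $t\le\frac12$ and $t\ge\frac12$ separately, we see that
\[
\xi^1-\xi^0\ge\min\big\{\mathsf q(\vartheta+)-\mathsf q(\tfrac\vartheta2),\ \mathsf q(\tfrac{1+\vartheta}2)-\mathsf q(\vartheta-)\big\}.
\]
The right side is positive if $\vartheta$ is a jump of $\mathsf q$. If $\mathsf q$ is continuous, it is positive when the value $\mathsf q(\vartheta)$ is taken only once, and all but countably many values of $\mathsf q$ have this property. So the law is splittable.

\subsection{The bottom of the spectrum}

\begin{proof}[Proof of Corollary~\ref{cor:lif}]
Here $h_x=\deg(x)+V_x$. If $V_x$ is non-constant, we are in Case I for some $p$ and $g$. Otherwise $V\equiv0$ and $\mu_{xy}$ is non-constant. Since $h_x\ge1$, we are then in Case II for every $E_*\le\frac12$.

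Let $E_*\in[0,E]$, $B=B(x,\ell)$ and $M'=2M_\Gamma+\operatorname{ess\,sup}V_x$. On the event in \eqref{eqn:lif} we have $\ell^{-1/2}\le H^B-E_*\le M'$. The same inequalities hold after cutting a vertex $y\in B$, since this replaces $H^B$ by $H^{B\setminus\{y\}}\oplus h_y$. In the series
\[
G^B(E_*)=\frac1{M'}\sum_{n\ge0}\Big(1-\frac{H^B-E_*}{M'}\Big)^n,
\]
the $(x,y)$ entry of the $n$th term vanishes for $n<d(x,y)$. Hence $\|G^B(E_*)\|\le\ell^{1/2}$, and $|G^B(x,y;E_*)|\le\ell^{1/2}\exp(-\ell^{1/2}/M')$ when $d(x,y)=\ell$. So $B$ is good if $\ell$ is large. Finitely many of the intervals given by Theorem~\ref{thm:crit} cover $[0,E]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bottom}]
Put $\widetilde V_x=V_x+\sum_{y\sim x}(1-\mu_{xy})$, so that
\begin{equation}\label{eqn:form}
\langle f,Hf\rangle=\sum_{\{x,y\}\in\mathcal E}\mu_{xy}|f(x)-f(y)|^2+\sum_x\widetilde V_x|f(x)|^2 .
\end{equation}
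There is $c\in(0,\frac12]$ with $\P(\widetilde V_x\ge c)\ge c$ for all $x$. Call $x$ \emph{absorbing} if $\widetilde V_x\ge c$. Let $s=\lceil\log^2\ell\rceil$ and $B=B(x_0,\ell)$. Every ball of radius $s$ contains a geodesic of length $s$, and hence at least $s/2$ pairwise non-adjacent vertices. The variables $\widetilde V_x$ at these vertices are independent. So with probability at least $1-\ell^\alpha(1-c)^{s/2}$, every vertex of $B$ is within distance $s$ of an absorbing vertex.

On this event, join each $x\in B$ by a geodesic to a nearest absorbing vertex $x^*$. Every edge of this path has a non-absorbing endpoint, so its weight is at least $1-c\ge c$. By the Cauchy--Schwarz inequality,
\[
|f(x)|^2\le\frac{s+1}c\Big(\sum_{\{u,u'\}\text{ in the path}}\mu_{uu'}|f(u)-f(u')|^2+\widetilde V_{x^*}|f(x^*)|^2\Big).
\]
Each edge and each vertex is used by at most $s^\alpha$ of the paths. Summing over $x\in B$, for $f$ supported in $B$, gives $\inf\sigma(H^B)\ge c/(2s^{\alpha+1})$. For large $\ell$ this proves \eqref{eqn:lif} with $E=\ell^{-1/2}$. By Corollary~\ref{cor:lif}, $H$ is localized in $[0,\ell^{-1/2}]$.

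It remains to locate the spectrum. Let $t>0$. By polynomial growth, every vertex $x$ has a radius $n$, bounded in terms of $t$ and $\alpha$, with $|B(x,n+1)|\le(1+t)|B(x,n)|$. Consider infinitely many disjoint balls $B(x,n+1)$ of this kind. Almost surely, $V$ and $1-\mu$ are at most $t$ throughout one of them. Testing \eqref{eqn:form} with the indicator function of $B(x,n)$ gives $\inf\sigma(H)\le3M_\Gamma t$. Hence $\inf\sigma(H)=0$ almost surely.

Finally, suppose that $Hf=0$ and $f(x)\ne0$. By \eqref{eqn:form}, $\widetilde V_x=0$, so $\mu_{xy}=1$ and $f(y)=f(x)$ for all $y\sim x$. Then $f$ is a nonzero constant, which is not in $\ell^2(\V)$. So $0$ is not an eigenvalue. Since the spectrum near $0$ is pure point, $0$ is a limit of distinct eigenvalues.
\end{proof}

\subsection{Strong disorder}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Let $\ell=\lceil\ell_*(\alpha,\frac12,2)\rceil$ and $\eps_0=\frac12\ell^{-33\alpha^3-\alpha}$. After rescaling $\lambda$, we may assume $|V_x|\le1$. As the length of an interval tends to zero, the largest mass that it can carry tends to the mass of the largest atom. So there is $g\ge2$ such that
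\[
\P(|V_x-a|\le2/g)\le2\eps_0\qquad\text{for all }a\in\R .
\]
Take $\vartheta=\frac12$ in \eqref{eqn:split}. The interval $[\xi^0,\xi^1]$ has mass at least $\frac12$, so $\xi^1-\xi^0\ge1/g$. Thus $V_x$ is $(\frac12,g)$-splittable.

For $\lambda\ge2M_\Gamma$, the operator $H/\lambda$ has the form \eqref{eqn:Hgen} with $M=2$, and it is in Case I. Its spectrum lies in $[-2,2]$, and it differs from multiplication by $V$ by at most $2M_\Gamma/\lambda$ in norm. Fix $E_*$ and $B=B(x,\ell)$. With probability at least $1-2\eps_0\ell^\alpha=1-\ell^{-33\alpha^3}$, we have $|V_y-E_*|>2/g$ for all $y\in B$. On this event, if $\lambda\ge2M_\Gamma g$, the Green's function of $H/\lambda$ in $B$ has norm at most $g$, and its off-diagonal entries are at most $M_\Gamma g^2/\lambda$. So $B$ is good once $\lambda$ exceeds a threshold that does not depend on $x$ or $E_*$. Finitely many of the intervals given by Theorem~\ref{thm:crit} cover $[-2,2]$.
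\end{proof}

\end{document}
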